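\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prp}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Hh}{\mathbb H}
\newcommand{\F}{\mathbb F}\newcommand{\G}{\mathbb G}
\newcommand{\M}{\mathcal M}\newcommand{\J}{\mathcal J}\newcommand{\CC}{\mathcal C}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}

\title{Sparse $q$-hypergeometric series and a question of Andrews}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
In 1986, Andrews asked about $q$-series whose coefficients do not tend to infinity. The classical examples, beginning with Euler's pentagonal number theorem, are hypergeometric sums in which almost everything cancels and a theta or false theta function remains. We prove that cancellation on this scale has no other outcome. If an Eulerian series, in any number of summation variables, has integer coefficients of polynomial growth and only $O(\sqrt X)$ of the first $X$ are nonzero, then it is a polynomial plus a finite sum of partial theta functions. This is a theorem of Serre--Stark type with no modularity hypothesis. The main step is an oscillating asymptotic expansion for the smoothed coefficients of every Eulerian series of polynomial growth.
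\end{abstract}
\maketitle

\section{Introduction and statement of results}

In \cite{Andrews}, Andrews drew attention to two series from Ramanujan's ``Lost'' Notebook,
\[
\sigma(q):=\sum_{n\ge0}\frac{q^{n(n+1)/2}}{(-q;q)_n},\qquad
v_1(q):=\sum_{n\ge0}\frac{q^{n(n+1)/2}}{(-q^2;q^2)_n}.
\]
Throughout, $e(u):=e^{2\pi iu}$, $q:=e(\tau)$ with $\tau\in\Hh$, and $(w;q)_n:=\prod_{k=0}^{n-1}(1-wq^k)$. His conjectures on $\sigma$ were proved by Andrews, Dyson and Hickerson \cite{ADH}: its coefficients are unbounded, yet almost all of them vanish. Cohen \cite{Cohen} traced this behavior to a Maass form. Folsom, Males, Rolen and Storzer \cite{FMRS} showed that the coefficients of $v_1$ oscillate with exponentially growing amplitude. They deduced Andrews' conjecture on their signs and a density one version of his conjecture on their growth. His further conjectures on sign patterns are treated in \cite{EB,Kalita,KKSW}.

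Behind these examples lies Andrews' general question of which $q$-series have small coefficients. The series $\sigma$ was a surprise because the familiar cases look like
\begin{equation}\label{eq:euler}
\sum_{n\ge0}\frac{(-1)^nq^{n(n+1)/2}}{(q;q)_n}=\sum_{j\in\Z}(-1)^jq^{j(3j+1)/2},\qquad
\sum_{n\ge0}\frac{(-1)^nq^{n(n+1)/2}}{(-q;q)_n}=\sum_{j\ge0}q^{j(3j+1)/2}(1-q^{2j+1}).
\end{equation}
In these identities of Euler and Rogers, only about $\sqrt X$ of the first $X$ coefficients survive. Many such identities are known, and the surviving exponents are always values of quadratic polynomials. We prove that this is forced.

An \emph{Eulerian sum} is a series
\begin{equation}\label{eq:def}
\sum_{n\in\N_0^r}P(n)\,e(a\cdot n)\,q^{Q(n)+b\cdot n}\prod_{i=1}^p(w_i;q)_{\ell_i(n)}^{\varepsilon_i}.
\end{equation}
Here $P$ is a complex polynomial, $a,b\in\Q^r$, and $Q(n)=\frac12n^THn$ with $H$ symmetric and integral. We require $Q>0$ on $\R_{\ge0}^r\setminus\{0\}$. The $\ell_i$ are linear forms with coefficients in $\N_0$, $\varepsilon_i=\pm1$, and $w_i=e(\alpha_i+\beta_i\tau)$ with $\alpha_i,\beta_i\in\Q$ and $w_i\notin q^{-\N_0}$. An \emph{Eulerian series} is a finite linear combination of Eulerian sums over $\C(q^{1/N})$, for some $N$.

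Symbols in base $q^k$ are included, since $(w;q^k)_n=\prod_{\zeta^k=1}(\zeta w^{1/k};q)_n$. The Eulerian series form a ring. It contains $\sigma$, $v_1$, the Andrews--Gordon sums, all eta-quotients and, after rescaling $q$, all Nahm sums.

\begin{theorem}\label{thm:main}
Let $f=\sum_{n\ge0}a(n)q^n$ be an Eulerian series with integer coefficients of polynomial growth. Then
\begin{equation}\label{eq:sparse}
\#\{n\le X: a(n)\ne0\}=O(\sqrt X)
\end{equation}
if and only if
\begin{equation}\label{eq:theta}
f=P_0(q)+\sum_{i=1}^k\sum_{j\ge0}A_i(j)\,q^{Q_i(j)},
\end{equation}
where $P_0\in\Z[q]$, the $A_i$ are integer-valued polynomials, and the $Q_i$ are quadratic polynomials mapping $\N_0$ to $\N_0$. If in addition the $a(n)$ are bounded, the $A_i$ may be taken constant. If the count in \eqref{eq:sparse} is $o(\sqrt X)$, then $f$ is a polynomial.
\end{theorem}

\begin{remarks}\
\begin{enumerate}
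\item In particular, there is no identity like \eqref{eq:euler} for $\sum q^{n^3}$, or for $\sum q^{p^2}$ over the primes, however many summation variables are allowed.
\item The closest earlier results concern modular forms. Serre and Stark \cite{SS} proved that congruence forms of weight $\frac12$ are theta series. Vign\'eras \cite{Vigneras}, Ono and Robins \cite{OR}, and Ono \cite{Ono} studied modular forms with sparse support. An Eulerian series is in general not modular, and neither is the right side of \eqref{eq:theta}.
\end{enumerate}
\end{remarks}

\subsection{The transformation of $f$}
For $x\in\R$, let $\M_x$ be the field of germs of meromorphic functions at $\tau=x$, and put $\gamma_c\tau:=\tau/(1+c\tau)$. We say that $f$ has \emph{property} (Q) if, for some $N$, it lies in a finite-dimensional $\C(q^{1/N})$-space $V$ of $N$-periodic meromorphic functions on $\Hh$ such that
\[
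g\circ\gamma_c\in\M_xV\qquad\text{for all }g\in V,\ c\in N\Z,\text{ and }x\in\R\text{ with }1+cx>0.
\]
Here $\M_xV$ is the $\M_x$-span of $V$. Its elements are germs of functions on upper half-neighborhoods of $x$.

\begin{theorem}\label{thm:Q}
Every Eulerian series has property \textup{(Q)}.
\end{theorem}

This is a form of holomorphic quantum modularity. The principle comes from the work of Garoufalidis with Kashaev \cite{GK}, Zagier \cite{GZ} and Wheeler \cite{GW} on state integrals. We give a proof because we need it with no nondegeneracy assumptions.

\subsection{The asymptotics of $a(n)$}
We smooth the coefficients over windows of length about $\sqrt n$. For $\phi\in C_c^\infty(\R)$, let
\[
S_f(t,\phi):=\sum_{n\ge0}a(n)\,\phi\Big(\frac{n-t^2}{2t}\Big).
\]
An \emph{index set} is a set of pairs $(\rho,l)\in\C\times\N_0$ which, for each $A$, has only finitely many members with $\re\rho\ge-A$.

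\begin{theorem}\label{thm:osc}
Let $f=\sum_{n\ge0}a(n)q^n$ have property \textup{(Q)} and coefficients of polynomial growth. There exist real numbers $\kappa_1,\dots,\kappa_R$, an index set, and distributions
\[
\nu^t_{\rho,l}(u)=\sum_{\omega\in\Omega}p_{\rho,l,\omega}(u)\,e(-\omega(t+u)),\qquad
\Omega:=\Big\{\pm2\sqrt\eta:\ 0<\eta\in\bigcup_{i}\big(\kappa_i+\tfrac1N\Z\big)\Big\},
\]
with the following properties.
\begin{enumerate}
\item For fixed $(\rho,l)$, the $p_{\rho,l,\omega}$ are polynomials of bounded degree whose coefficients grow at most polynomially in $\omega$.
\item For every $A$, all sufficiently large $K$, and every $\psi\in C_c^\infty(\R)$, as $t\to\infty$,
\[
S_f(t,\psi^{(K)})=\sum_{\re\rho\ge-A}t^\rho(\log t)^l\,\langle\nu^t_{\rho,l},\psi^{(K)}\rangle+O(t^{-A}).
\]
\item If $f$ does not continue across any arc of the unit circle, then some $\nu^t_{\rho,l}$ is nonzero and has all its $p_{\rho,l,\omega}$ constant.
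\end{enumerate}
\end{theorem}

This expansion generalizes Vorono\"{\i}'s formula. To deduce Theorem \ref{thm:main}, we treat the phases $e(-\omega t)$ from different square classes as independent random variables, as Heath-Brown \cite{HB} did in the divisor problem. The gaps in $f$ then force every term of the expansion to come from finitely many arithmetic progressions. This step is in the spirit of the theory of crystalline measures \cite{LO}. Integrality finally turns the asymptotic statement into an identity.

Section \ref{sec:prelim} collects preliminaries. Sections \ref{sec:Q}, \ref{sec:osc} and \ref{sec:main} prove Theorems \ref{thm:Q}, \ref{thm:osc} and \ref{thm:main}, respectively. In Section \ref{sec:end} we return to bounded coefficients and describe what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{The quantum dilogarithm}
Put $\varpi(z,\tau):=(e(z);q)_\infty$. For a nonzero integer $c$ and $\alpha\in\frac1c\Z$, write $J:=1+c\tau$ and
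\[
\Phi_\alpha(y):=\frac{\varpi(\alpha+y/J,\tau/J)}{\varpi(\alpha+y,\tau)}.
\]

\begin{lemma}\label{lem:fad}
Let $x\in\R$ with $1+cx>0$. The function $\Phi_\alpha$ extends meromorphically to all $y\in\C$ and all $\tau$ in a complex neighborhood of $x$. Its divisor is a locally finite sum of lines $\alpha+y=k\tau+l$ with $k,l\in\Z$. For $|\re y|\le2|\im y|$ and $|y|$ large, uniformly in $\tau$,
\[
\log|\Phi_\alpha(y)|=\begin{cases}O(1)&\text{if }\im y>0,\\ \log|e(cy^2/2J)|+O(|y|)&\text{if }\im y<0.\end{cases}
\]
\end{lemma}

These facts are known. In the notation of \cite[\S2.2]{RW}, $1/\Phi_\alpha(y)=\Phi_{\gamma_c,0,c\alpha}(y+\alpha;\tau)$ is the modular quantum dilogarithm of Garoufalidis, Kashaev and Zagier. For $c>0$ it is a finite product of translates of Faddeev's function with parameter $J$ \cite[Proposition 2]{RW}, and these tend to $1$ in the upper cone \cite[Appendix A]{AK}. The reflection formula \cite[Proposition 1]{RW} gives the lower cone. The case $c<0$ follows by exchanging $\tau$ and $\gamma_c\tau$.

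\subsection{A Dolbeault lemma}
Let $U$ be a polydisc. A smooth form on $(\C/\Z)^r\times U$ is \emph{moderate} if, for a single $L$, all its derivatives are $O(e^{L|\im z|})$. A moderate holomorphic function is a Laurent polynomial in $e(z_1),\dots,e(z_r)$ with coefficients holomorphic on $U$.

\begin{lemma}\label{lem:dbar}
After shrinking $U$, every $\bar\partial$-closed moderate $(0,k)$-form with $k\ge1$ is $\bar\partial$ of a moderate form.
\end{lemma}
\begin{proof}
The usual induction reduces this to solving $\partial h/\partial\bar\zeta=g$ in one coordinate $\zeta$, while preserving moderation and holomorphy in the others. For a coordinate of $U$, use a cutoff and the Cauchy transform. For $\zeta\in\C/\Z$, use a cutoff to write $g=g_++g_-$ with $g_\pm$ supported in $\pm\im\zeta\ge-1$. Convolve $g_\pm$ with the fundamental solution $2i\,e(\mp L'\zeta)/(e(\zeta)-1)$, where $L'>L$ is an integer.
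\end{proof}

\subsection{Difference equations}
We use the following classical theorem of Birkhoff--Trjitzinsky and Turrittin; see \cite{Immink} and \cite[Chapters 6 and 11]{PS}.

\begin{prp}\label{prp:BT}
Let $\mathbf A$ be an invertible matrix meromorphic at $w=\infty$. The system $\mathbf y(w+N)=\mathbf A(w)\mathbf y(w)$ has a formal fundamental matrix $\widehat{\mathbf H}(w)e^{\mathbf D(w)}w^{\mathbf M}$. Here $\widehat{\mathbf H}$ is invertible over $\C((w^{-1/m}))$ for some $m$, the matrix $\mathbf D$ is diagonal with entries
\begin{equation}\label{eq:D}
\mu w\log w+\sum_{k=1}^mc_kw^{k/m}\qquad(\mu\in\Q),
\end{equation}
and $\mathbf M$ is constant and commutes with $\mathbf D$. On each half-strip $\pm\re w>C$, $|\im w|<1$, with $C$ large, and for any given branch of $\log w$, there is a holomorphic fundamental matrix $\mathbf He^{\mathbf D}w^{\mathbf M}$ with $\mathbf H$ asymptotic to $\widehat{\mathbf H}$.
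\end{prp}

\subsection{Asymptotics along sets of positive density}
Let $\widehat M=\sum c_{\rho,l}j^\rho(\log j)^l$ be a formal series over an index set. We write $M(j)\sim\widehat M$ along $\J\subset\N$ if, for every $A$, the terms with $\re\rho\ge-A$ approximate $M(j)$ on $\J$ with error $O(j^{-A})$. Part (2) below adapts an argument of D\"orge \cite{Dorge}.

\begin{lemma}\label{lem:dens}
Suppose that $M(j)\sim\widehat M$ along a set $\J$ of positive upper density.
\begin{enumerate}
\item If $M(j)=O(j^{-A})$ on $\J$, then $c_{\rho,l}=0$ whenever $\re\rho>-A$.
\item If $M(j)\in\Z$ on $\J$, then $\widehat M\in\Q[j]$, and $M(j)=\widehat M(j)$ for large $j\in\J$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The leading part of a nonzero $\widehat M$ is $j^s(\log j)^l\Theta(\log j)$, where $s$ is real and $\Theta\ne0$ is a finite sum of exponentials with real frequencies. The translates of $\Theta$ lie in a compact family of nonzero analytic functions. Hence the upper density of $\{j:|\Theta(\log j)|<\delta\}$ tends to $0$ with $\delta$. Thus $|M(j)|\gg j^s$ for infinitely many $j\in\J$.

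(2) Choose $k$ such that all exponents in the derivative $\widehat M^{(k)}$ have negative real part. There are integers $h_0<\dots<h_k$ such that all $j+h_i$ lie in $\J$ for a set of $j$ of positive upper density. The divided difference of $M$ at these points is rational with bounded denominator. It has an expansion $\widehat M^{(k)}/k!+c\,\widehat M^{(k+1)}+\cdots$, so it tends to zero and is eventually zero. By (1), $\widehat M^{(k)}=0$, so $\widehat M$ is a polynomial.

Its leading coefficient is a limit of divided differences with bounded denominators, hence is rational. Subtracting that term and repeating gives $\widehat M\in\Q[j]$. Finally, $M(j)-\widehat M(j)$ tends to zero and has bounded denominator.
\end{proof}

\subsection{Thin sets of frequencies}

\begin{lemma}\label{lem:pell}
Let $\F\subset\R$ be a finitely generated field and let $\kappa\in\F$ be irrational. Then $\sum\eta^{-1/2}<\infty$, where $\eta$ runs over the positive elements of $\kappa+\frac1N\Z$ with $\sqrt\eta\in\F$.
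\end{lemma}
\begin{proof}
These square roots lie in a fixed finite extension of $\Q(\kappa)$. If $\kappa$ is transcendental, they generate distinct quadratic extensions of $\Q(\kappa)$, so there are only finitely many.

Otherwise they lie in a Galois number field, which has an automorphism $\iota$ with $\iota\kappa\ne\kappa$. The numbers $x_\pm:=\sqrt\eta\pm\iota\sqrt\eta$ have bounded denominators, and $x_+x_-=\kappa-\iota\kappa$. So $x_+$ generates one of finitely many fractional ideals. For $\eta\le Y$, all conjugates of $x_+$ and $1/x_+$ are $O(\sqrt Y)$. Dirichlet's unit theorem leaves $O((\log Y)^C)$ possibilities for $x_+$, and $x_+$ determines $\eta$.
\end{proof}

\begin{lemma}\label{lem:thin}
Let $\omega$ run over distinct nonzero real numbers with $\sum1/|\omega|<\infty$, and let $c_\omega$ grow polynomially. If the distribution $\sum c_\omega e(-\omega u)$ vanishes on an open interval, then all $c_\omega$ vanish.
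\end{lemma}
\begin{proof}
Fix $\omega_0$. Convolve a narrow bump function with the uniform probability measures on $[0,1/|\omega|]$ for all sufficiently large $|\omega|$. The result has arbitrarily small support, and its Fourier transform vanishes at those $\omega$ but not at $\omega_0$. A differential operator removes the finitely many other $\omega\ne\omega_0$. Pairing with a translate of this test function gives $c_{\omega_0}=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:Q}}\label{sec:Q}

Property (Q) is preserved by sums and by multiplication by rational functions of $q^{1/N}$. It therefore suffices to treat \eqref{eq:def}. Let $N$ be an even common denominator of its rational parameters. We adjoin the factors $(q;q)_{n_h}$ and $(q;q)_{n_h}^{-1}$ to the product for each $1\le h\le r$.

\subsection{A deformation}
Introduce small parameters $u\in\C$ and $v\in\C^r$. Put $u_i:=u$ if $\varepsilon_i=1$, and $u_i:=0$ otherwise. For $m\in\N_0$ and $n\in\Z^r$, define
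\begin{align*}
y_{i,m}(z)&:=\ell_i(z)+(\beta_i-\varepsilon_im)\tau+u_i,\\
T_m(n)&:=e\big(a\cdot n+Q(n)\tau+(b\tau+v)\cdot n\big)\prod_i\varpi\big(\alpha_i+y_{i,m}(n\tau),\tau\big)^{-\varepsilon_i}.
\end{align*}
The adjoined factors make $T_m(n)$ vanish unless all $n_h\ge-m$. Hence
\[
I_m(\psi):=\sum_{n\in\Z^r}\psi(n\tau)T_m(n)
\]
converges absolutely for every moderate function $\psi$, for $\tau\in\Hh$ and small $u\ne0$. For holomorphic $\psi$ it has a pole of order at most $p$ at $u=0$. The sum \eqref{eq:def} is the value at $u=v=0$ of
\begin{equation}\label{eq:recover}
P\Big(\frac{1}{2\pi i}\frac\partial{\partial v}\Big)\frac{I_0(1)}{T_0(0)},
\end{equation}
and $I_0(1)$ and $T_0(0)^{\pm1}$ are holomorphic there.

For $k\in\Z^r$ we have $T_m(n+k)=R_{k,m,m'}(n\tau)T_{m'}(n)$, where
\[
R_{k,m,m'}(z):=e\big(a\cdot k+Q(k)\tau+(b\tau+v)\cdot k+k^THz\big)
\prod_i\left(\frac{\varpi(\alpha_i+y_{i,m'}(z),\tau)}{\varpi(\alpha_i+y_{i,m}(z+k\tau),\tau)}\right)^{\varepsilon_i}.
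\]
If $m'\ge m+\max_i|\ell_i(k)|$, this is a Laurent polynomial in the $e(z_h)$ of degree $O(|k|+m'-m)$.

\begin{lemma}\label{lem:rank}
The sums $I_m(\psi)$, with $m\ge0$ and $\psi$ a monomial, span a space of finite dimension over $\C(q^{1/N},e(u),e(v_1),\dots,e(v_r))$.
\end{lemma}
\begin{proof}
We use the counting argument of \cite{WZ}. Take $B$ pairs $(m,\psi)$ and let $0\le k_h\le K$. Each of the $B(K+1)^r$ expressions $e(-v\cdot k)\psi((n+k)\tau)T_m(n+k)$ is a common $T_{m'}(n)$ times a Laurent polynomial over $\C(q^{1/N},e(u))$. The degree is at most $CK+C'$, where $C$ does not depend on the chosen pairs. If $B>(2C)^r$ and $K$ is large, these polynomials are linearly dependent. Summing the relation over $n$ gives a nontrivial relation among the $B$ sums.
\end{proof}

\subsection{The transformation law}
Fix $0\ne c\in N\Z$ and $x\in\R$ with $1+cx>0$. A tilde denotes the substitution $(\tau,u,v)\mapsto(\tau,u,v)/J$. Let $U$ be a small polydisc about $(\tau,u,v)=(x,0,0)$.

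\begin{prp}\label{prp:transform}
For each $m$ and each monomial $\psi$, we have $\widetilde{I_m(\psi)}=I_{m'}(\psi')$ for some $m'$ and some Laurent polynomial $\psi'$ with coefficients holomorphic on $U$.
\end{prp}
\begin{proof}
\emph{Step 1: comparing summands.} For $n,k\in\Z^r$, put $z=n\tau+k$ and $\tilde n=n-ck$. Then
\[
z/J=\tilde n\tilde\tau+k,\qquad \tilde n/J-n=-cz/J,\qquad Q(\tilde n)\tilde\tau-Q(n)\tau=cQ(k)-cQ(z)/J.
\]
Define the meromorphic function
\[
G(z):=\psi(z/J)\,e\Big(-\frac cJ\big(Q(z)+(b\tau+v)\cdot z\big)\Big)\prod_i\Phi_{\alpha_i}\big(y_{i,m}(z)\big)^{-\varepsilon_i}.
\]
By Lemma \ref{lem:fad}, only finitely many polar lines of the $i$th factor meet a given bounded set of values of $y_{i,m}$. The $i$th factor of $R_{0,m,m'}$ cancels them when $m'$ is large. Wherever all poles are cancelled in this way, the identities above give
\begin{equation}\label{eq:compare}
\psi(\tilde n\tilde\tau)\,\widetilde T_m(\tilde n)=(GR_{0,m,m'})(z)\,T_{m'}(n).
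\end{equation}

We work with formal expressions $\phi T_m$, where $\phi$ is a form on $\C^r\times U$, and identify $\phi T_m$ with $\phi R_{0,m,m'}T_{m'}$. With $\mathbf e_h$ the standard basis vectors, set
\[
X_h(\phi T_m):=\phi(z+\mathbf e_h)T_m,\qquad Y_h(\phi T_m):=\phi(z+\tau\mathbf e_h)R_{\mathbf e_h,m,m'}T_{m'}.
\]
Translation of forms means pullback. These operators commute with each other and with $\bar\partial$, taken in all the variables $z,\tau,u,v$.

The expression $GT_m$ is invariant under $Z_h:=X_hY_h^c$, which translates $z$ by $J\mathbf e_h$. For $\psi(z/J)$ and the products this is periodicity in $z/J$. The exponential factors contribute $e(ca_h-cQ(\mathbf e_h))=1$.

\emph{Step 2: a region of moderate growth.} For $y\in\R^r$, put
\[
\mathcal Q(y):=-cQ(y)-\frac c2\sum_{i:\,\ell_i(y)<0}\varepsilon_i\ell_i(y)^2 .
\]
Let $\varsigma:\R^r\to[-1,1]$ be a mollification of $\operatorname{sign}\mathcal Q$ at scale $1$. All derivatives of $\varsigma$ are bounded. For each $y$, either $\varsigma(y)=\operatorname{sign}\mathcal Q(y)=\pm1$ or $\mathcal Q(y)=O(1+|y|)$. Define real coordinates $(y,\xi)$ on $\C^r$ by
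\[
z=J\big((i+\varsigma(y))y+\xi\big).
\]
The translation $Z_h$ fixes $y$ and adds $\mathbf e_h$ to $\xi$.

Suppose $\xi$ is bounded. If $U$ is small, each $y_{i,m}(z)$ is either bounded or lies in the double cone of Lemma \ref{lem:fad}. So $GR_{0,m,m'}$ is holomorphic in this region for large $m'$, and
\[
|GR_{0,m,m'}(z)|\le\exp\Big(-2\pi\mathcal Q(y)\im\big(J(i+\varsigma(y))^2\big)+O(1+|y|)\Big).
\]
Since $\im(J(i\pm1)^2)=\pm2\re J$, this is $e^{O(1+|y|)}$. Cauchy's estimates give the same bound, up to polynomial factors, for all derivatives.

\emph{Step 3: periodization.} Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
\[
\chi_h:=\vartheta(\xi_h+1)-\vartheta(\xi_h),\qquad \varrho_h:=\bar\partial\,\vartheta(\xi_h).
\]
Then $\bar\partial\chi_h=(Z_h-1)\varrho_h$, and the other $Z_{h'}$ fix $\chi_h$ and $\varrho_h$. For a tuple $E=(h_1,\dots,h_k)$, define
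\[
\Psi_E:=\sum_{n\in\Z^r}X^n\Big(\varrho_{h_1}\wedge\dots\wedge\varrho_{h_k}\prod_{h\notin E}\chi_h\cdot GT_m\Big).
\]
On the support of the term in parentheses, $\xi$ is bounded and $|\re z|\ll1+|\im z|$. So $\Psi_E$ is a moderate $(0,k)$-form times $T_{m'}$.

Write $\Psi_k$ for the alternating family $(\Psi_E)_{|E|=k}$, and let $(\mathfrak d\Psi)_E:=\sum_h(Y_h^c-1)\Psi_{(h,E)}$. Then $\mathfrak d^2=0$. Periodization turns $Z_h$ into $Y_h^c$, so
\[
\bar\partial\Psi_k=\mathfrak d\Psi_{k+1},\qquad \Psi_{r+1}=0.
\]
Starting from $\phi_{r+1}=0$, Lemma \ref{lem:dbar} gives moderate families $\phi_r,\dots,\phi_1$ with $\bar\partial\phi_k=\Psi_k-\mathfrak d\phi_{k+1}$, since at each stage the right side is closed. Finally $\Psi_0-\mathfrak d\phi_1$ is holomorphic. After increasing $m'$, it equals $\psi'T_{m'}$ for a Laurent polynomial $\psi'$.

Now apply the functional $\phi T_{m'}\mapsto I_{m'}(\phi)$. It is invariant under each $Y_h$, so it kills $\mathfrak d\phi_1$. The translates of $\prod_h\chi_h$ by $J\Z^r$ form a partition of unity. By \eqref{eq:compare}, the functional therefore sends $\Psi_0$ to $\widetilde{I_m(\psi)}$.
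\end{proof}

\subsection{Removing the parameters}
Restrict to a line $(u,v)=s(1,v_0)$, where $1$ and the coordinates of $v_0\in\R^r$ are linearly independent over $\Q$. Put $\Bbbk:=\C(q^{1/N})$. The field in Lemma \ref{lem:rank} then embeds in $\Bbbk((s))$. Let $\mathcal L$ be the $\Bbbk[[s]]$-span of the Laurent expansions of all $I_m(\psi)/T_0(0)$ with $\psi$ a monomial. It has finite rank, and its elements have poles of order at most $p$.

Let $V_k$ be the $\Bbbk$-span of the coefficients of $s^{-p},\dots,s^k$ in elements of $\mathcal L$. Elements whose leading coefficients are independent over $\Bbbk$ are independent over $\Bbbk((s))$. So the possible leading coefficients in each degree form a finite-dimensional space, and $V_k$ is finite-dimensional.

By Proposition \ref{prp:transform} and Lemma \ref{lem:fad}, the transform $\tilde g$ of any $g\in\mathcal L$ is a combination of elements of $\mathcal L$ over $\M_x[[s]]$. Comparing coefficients of $s$ gives $V_k\circ\gamma_c\subset\M_xV_k$. Thus all Taylor coefficients of $I_0(1)/T_0(0)$ along our line have property (Q). The admissible $v_0$ are Zariski dense, so the value of \eqref{eq:recover} at the origin is a finite linear combination of such coefficients. \qed

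\section{Proof of Theorem \ref{thm:osc}}\label{sec:osc}

\subsection{The behavior of $f$ near $q=1$}
We may assume $f\ne0$. Let $F(w)$ be the value of $f$ at $\tau=-1/w$.

\begin{prp}\label{prp:cusp}
On each half-strip $\pm\re w>C$, $0<\im w<1$, there is a decomposition
\[
F(w)=\sum_{i=1}^RW_i(w)g_i(w),\qquad g_i(w)=\sum_{\eta\in\kappa_i+\frac1N\Z}b_i(\eta)e(\eta w).
\]
The $\kappa_i$ are real and the $b_i$ grow at most polynomially. The $W_i$ are holomorphic for $|\im w|<1$ and have asymptotic expansions in the functions $w^\rho(\log w)^l$ over an index set. If the expansion of $\sum_ib_i(\eta)W_i$ vanishes for every $\eta>0$, then $f$ continues across an arc.
\end{prp}
\begin{proof}
Put $d(x):=\dim_{\M_x}\M_xV$. Property (Q), applied to $c$ and $-c$, gives $d(\gamma_cx)=d(x)$ when $1+cx>0$. Also $d(x+N)=d(x)$. Hence
\[
d(\pm x_k)=d(0),\qquad x_k:=\gamma_{kN}(N)=\frac N{1+kN^2}\qquad(k\ge1).
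\]
A basis of $\M_0V$ spans $\M_xV$ for all $x$ near $0$. It is therefore still a basis at $\pm x_k$ for large $k$. Consequently, \emph{any independent family in $\M_0V$ remains independent at these points}.

In the variable $w$, the map $\gamma_c$ is translation by $-c$. Choose $R$ maximal such that the entries of $\mathbf F(w):=(F(w+mN))_{0\le m<R}$ are independent over $\M_0$. Then $\mathbf F(w+N)=\mathbf A(w)\mathbf F(w)$ for a companion matrix $\mathbf A$ meromorphic at infinity. It is invertible because the entries of $\mathbf F(w+N)$ are also independent.

For either half-strip and any branch of the logarithm, Proposition \ref{prp:BT} gives
\[
e^{\mathbf D(w)}\mathbf g(w)=w^{-\mathbf M}\mathbf H(w)^{-1}\mathbf F(w)
\]
with $\mathbf g$ holomorphic and $N$-periodic for $0<\im w<1$. No entry of $\mathbf g$ vanishes identically. Otherwise the entries of $\mathbf F$ would satisfy a nontrivial relation with coefficients holomorphic at one of the points above.

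We have $|F(w)|\ll(|w|^2/\im w)^{C}$, since the coefficients of $f$ grow polynomially. Evaluate along a progression $w_0\pm N\N$ on which no entry of $\mathbf g$ vanishes. We find that the real part of each entry \eqref{eq:D} is at most $O(\log|w|)$. Using both half-strips and all branches, we obtain this bound with $\arg w\to\pi k$ for every $k\in\Z$.

The cases $k=0,1$ give $\mu=0$, and then $\re c_m=0$. Suppose that $c'w^\beta$, with $0<\beta<1$, is the highest remaining nonzero term. Then $\re(c'e^{\pi i\beta k})\le0$ for all $k$. These numbers are periodic in $k$ with mean zero, so all vanish. This forces $c'=0$, a contradiction.

Thus $\mathbf D$ has entries $2\pi i\kappa_iw$ with $\kappa_i$ real. Let the $g_i$ be the entries of $e^{\mathbf D}\mathbf g$, and the $W_i$ those of the first row of $\mathbf Hw^{\mathbf M}$. We have $|g_i(w)|\ll(\im w)^{-C}$, so the $b_i$ grow polynomially. We put $b_i(\eta)=0$ outside $\kappa_i+\frac1N\Z$.

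For each $\eta$, the vector $e(\eta w)\mathbf Hw^{\mathbf M}(b_i(\eta))_i$ solves the companion system, so its entries are translates of the first. If the first has zero expansion, they all do, and hence all $b_i(\eta)$ vanish. If this happens for every $\eta>0$, the $g_i$ continue to $\im w<1$, and so $F$ continues across a real interval.
\end{proof}

\subsection{Stationary phase}
Let $\phi=\psi^{(K)}$ and $\widehat\phi(\omega):=\int\phi(u)e(-u\omega)\,du$. Write $f_\partial(x):=\sum a(n)e(nx)$ for the boundary distribution of $f$. Fourier inversion gives
\[
S_f(t,\phi)=\int_\R f_\partial\Big(\frac\omega{2t}\Big)e\Big(-\frac{t\omega}2\Big)\widehat\phi(\omega)\,d\omega .
\]
Insert the cutoff $\chi_t(\omega):=\chi(\omega t^{-1/2})-\chi(\omega t^{1/2})$, where $\chi\in C_c^\infty(\R)$ equals $1$ near $0$. The periodic distribution $f_\partial$ has finite order. The function $\widehat\phi$ decays rapidly and vanishes to order $K$ at $0$. So the error is $O(t^{C-K/2})$ with $C$ independent of $K$, which is acceptable for large $K$.

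On the support of $\chi_t$, the variable $w=-2t/\omega$ satisfies $t^{1/2}\ll|w|\ll t^{3/2}$. We may thus apply Proposition \ref{prp:cusp}. The expansions of the $W_i$ may be differentiated on the real axis, and the boundary values of the $g_i$ have finite order. Hence replacing the $W_i$ by sufficiently long truncations costs $O(t^{-A})$. We are left with finitely many terms of the form $t^\rho(\log t)^l$ times
\[
\sum_\eta b_i(\eta)\int_{\pm\omega>0}|\omega|^{-\rho}(\log|\omega|)^{l'}\,\widehat\phi(\omega)\chi_t(\omega)\,e\big(-t\varphi_\eta(\omega)\big)\,d\omega,\qquad
\varphi_\eta(\omega):=\frac\omega2+\frac{2\eta}\omega.
\]

If $\eta\le0$, or if $\eta>0$ and $|\omega|/(2\sqrt\eta)$ is bounded away from $1$, then
\[
|\omega\varphi_\eta'(\omega)|\asymp|\omega|+|\eta/\omega|.
\]
Each integration by parts then gains a factor $\gg t^{1/2}(1+|\eta|)^{1/2}$. These ranges contribute $O(t^{-A})$ in total.

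For $\eta>0$, the stationary points are $\omega_0=\pm2\sqrt\eta$. They are bounded away from zero, and
\[
\varphi_\eta(\omega_0y)=\tfrac12\omega_0(y+y^{-1}).
\]
Those with $|\omega_0|>t^{1/4}$ are negligible by the decay of $\widehat\phi$. Near the others $\chi_t=1$. The method of stationary phase gives $e(-t\omega_0)$ times an expansion in the powers $t^{-1/2-k}$, $k\ge0$. Its coefficients are combinations of the values
\[
\widehat\phi^{(m)}(\omega_0)=\int(-2\pi iu)^me(-\omega_0u)\phi(u)\,du\qquad(m\le2k),
\]
with weights of polynomial growth in $\omega_0$. The remainders are summable over $\eta$, again by the decay of $\widehat\phi$. Collecting terms proves (1) and (2).

For a given $\omega_0$, the term with $k=0$ is a nonzero constant times
\[
t^{-1/2}e(-t\omega_0)\,\widehat\phi(\omega_0)\sum_ib_i(\eta)W_i(-2t/\omega_0).
\]
If $f$ has no continuation, Proposition \ref{prp:cusp} shows that one of these terms has a nonzero expansion. Among all exponents occurring in these expansions, take one of largest real part. It receives no contribution from $k\ge1$, so its polynomials are constant. This proves (3). \qed

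\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

A series of the form \eqref{eq:theta} is Eulerian and satisfies \eqref{eq:sparse}. For the converse, we assume only that $f$ has property (Q), has integer coefficients of polynomial growth, and satisfies \eqref{eq:sparse}.

\subsection{The expansion lives on finitely many progressions}
A \emph{comb} on a real arithmetic progression $(t_j)_{j\in\Z}$ is a distribution $\sum_jP(d/du)\delta_{t_j}$, where $P$ is a polynomial and $\delta_{t_j}$ is the Dirac mass.

\begin{prp}\label{prp:combs}
There is a finite set $\CC$ of progressions, pairwise disjoint or with incommensurable steps, with the following property. For each $(\rho,l)$ and all large $K$,
\[
\frac{d^K}{du^K}\nu^t_{\rho,l}(u)=\sum_ku^k\lambda_k(t+u),
\]
where the sum is finite and each $\lambda_k$ is a sum of combs on progressions in $\CC$.
\end{prp}
\begin{proof}
\emph{Step 1: frequencies.} Let $\F:=\Q(\kappa_1,\dots,\kappa_R)$. Divide $\Omega$ into classes modulo $\F^\times$. Since $\omega^2\in\F$, representatives of distinct classes are linearly independent over $\F$.

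The rational values of $\omega^2$ have a common denominator $N'$. The corresponding $\omega$ lie in the groups $p_d^{-1}\Z$, where $d$ is squarefree and $p_d:=\sqrt{N'/d}$. Each class meets only finitely many of these groups, because $\F$ has finitely many quadratic subfields.

Let $\G$ be the compact dual of the discrete $\Q$-vector space spanned by $\Omega$. Let $\G'$ be the compact dual of the discrete group generated by the numbers $\im\rho$. For $t\ge1$, define points of these groups by
\[
\theta_t(\omega):=e(-\omega t),\qquad \theta'_t(y):=t^{iy}.
\]
By Weyl's criterion, $(\theta_t,\theta_t')$ is equidistributed in $\G\times\G'$ with respect to $dt/t$.

For $\theta\in\G$, a superscript $\theta$ on a trigonometric series means that $e(-\omega t)$ is replaced by $\theta(\omega)$. On $p_d^{-1}\Z$, the character $\theta$ has the form $\omega\mapsto e(-\omega s_d)$. Under Haar measure, the $s_d\in\R/p_d\Z$ are independent and uniformly distributed. We say that a progression of step $p_d$ \emph{hits} a set at $\theta$ if its translate by $-s_d$ meets that set.

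\emph{Step 2: gaps.} For $0<\delta<1$, let $\mathcal G_\delta$ be the set of $t\ge1$ such that $a(n)=0$ whenever $|n-t^2|<2\delta t$. Each nonzero coefficient excludes an interval of length $2\delta$. By \eqref{eq:sparse}, the complement of $\mathcal G_\delta$ in $[1,T]$ has measure at most $L\delta T$, for a constant $L$.

Push the measure $dt/(t\log T)$ on $\mathcal G_\delta\cap[1,T]$ forward to $\G\times\G'$, and let $m_\delta$ be a weak limit point as $T\to\infty$. Then $m_\delta$ is bounded above by Haar measure and has mass at least $1-L\delta$. Its support $E_\delta$ therefore has Haar measure at least $1-L\delta$.

We argue by induction over the pairs $(\re\rho,l)$, in decreasing lexicographic order. At each stage we obtain the asserted form using finitely many progressions with steps among the $p_d$. We also prove:
\begin{equation}\label{eq:miss}
\text{for every $\delta$, at almost every point of $E_\delta$, none of these progressions hits $(-\delta,\delta)$.}
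\end{equation}
For a finite set of distinct such progressions, the probability that one hits $(-\delta,\delta)$ is $2\delta\sum1/p_d+O(\delta^2)$. Thus \eqref{eq:miss} implies $\sum1/p_d\le L/2$. Any set of progressions satisfying \eqref{eq:miss} therefore has at most $L\sqrt{N'}/2$ members. In particular, the induction produces a finite set $\CC$.

\emph{Step 3: vanishing of the next term.} Consider the stage $(s,l)$. Take $K$ large enough for all earlier stages and for Theorem \ref{thm:osc} with some $A>-s$. For $\psi$ supported in $(-\delta,\delta)$, put
\[
\Xi_\psi(\theta,\theta'):=\sum_{\re\rho=s}\theta'(\im\rho)\,\langle\nu^\theta_{\rho,l},\psi^{(K)}\rangle.
\]
This is a continuous function. Let $Z$ be the closed set on which an earlier progression hits the support of $\psi$. By \eqref{eq:miss}, $m_\delta(Z)=0$.

If $t\in\mathcal G_\delta$ and $(\theta_t,\theta_t')\notin Z$, then $S_f(t,\psi^{(K)})$ and all earlier terms of its expansion vanish. So $\Xi_\psi(\theta_t,\theta_t')\to0$ along such $t$. It follows that $\Xi_\psi=0$ almost everywhere for $m_\delta$, and hence on $E_\delta$.

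\emph{Step 4: separating components.} If a function on a compact group vanishes on a measurable set, then its derivative along a one-parameter subgroup vanishes almost everywhere on that set. This follows from Fubini's theorem and the corresponding fact on $\R$. Write
\[
\frac{d^K}{du^K}\nu^\theta_{\rho,l}=\sum_ku^k\mu^\theta_{\rho,k},
\]
where the $\mu^\theta_{\rho,k}$ are trigonometric series with constant coefficients. We apply the principle to $\Xi_\psi$, for a countable dense set of $\psi$, in three ways. The series can be differentiated termwise because $\widehat\psi$ decays rapidly.

\begin{itemize}
\item The flow $\theta'(y)\mapsto\theta'(y)e^{ihy}$ multiplies the term indexed by $\rho$ by $i\im\rho$. Repeated differentiation separates the different $\rho$.
\item The derivative along $\theta(\omega)\mapsto\theta(\omega)e(-h\omega)$, minus the derivative in $u$, sends $\sum u^k\mu_{\rho,k}^\theta$ to $-\sum ku^{k-1}\mu_{\rho,k}^\theta$. Repeating this separates the different $k$.
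\item Given a class $W$, let $\pi_W$ be the $\Q$-linear map which is the identity on $W$ and zero on the other classes. The derivative along $\theta(\omega)\mapsto\theta(\omega)e(-h\pi_W\omega)$ extracts the part $\mu_W^\theta$ of $d\mu_{\rho,k}^\theta/du$ with frequencies in $W$.
\end{itemize}
So each $\mu_W^\theta$ vanishes on $(-\delta,\delta)$ at almost every point of $E_\delta$.

Apply to $\mu_W^\theta$ the difference operators of step $p_d$, for the finitely many $d$ such that $p_d^{-1}\Z$ meets $W$. If there are $D$ of them, the result vanishes on $(-\delta,\delta)$ with probability at least $1-2^DL\delta$. This is positive for small $\delta$. The operators remove exactly the frequencies with rational square. By Lemma \ref{lem:pell}, applied to the field generated by $\F$ and one element of $W$, the remaining frequencies satisfy $\sum1/|\omega|<\infty$. Lemma \ref{lem:thin} shows that their coefficients vanish.

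Only frequencies in the groups $p_d^{-1}\Z$ are left, and the $p_d^{-1}$ are linearly independent over $\Q$. As in the third item above, each $p_d$-periodic component of $d\mu_{\rho,k}^\theta/du$ vanishes on $(-\delta,\delta)$ at almost every point of $E_\delta$. So every progression of step $p_d$ in the support of that component (taken at $\theta=1$) satisfies \eqref{eq:miss}.

By Step 2 there are finitely many such progressions in all. Hence $d\mu_{\rho,k}/du$ is a finite sum of combs. After sufficiently many further derivatives, $\sum u^k\mu_{\rho,k}$ has the asserted form. This completes the induction.
\end{proof}

We record two consequences. Let $\psi$ be supported in $(-\delta,\delta)$, and let $K$ be large in terms of $A$. If $t$ is at distance more than $\delta$ from every progression in $\CC$, then
\begin{equation}\label{eq:off}
S_f(t,\psi^{(K)})=O(t^{-A}).
\end{equation}
Next let $(t_j)$ be a progression in $\CC$, with $\delta$ small compared to its step. Call $j$ \emph{isolated} if no other progression in $\CC$ comes within $2\delta$ of $t_j$. By equidistribution, the other $j$ have density $O(\delta)$. For isolated $j$,
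\begin{equation}\label{eq:on}
S_f(t_j,\psi^{(K)})=\sum_{\re\rho\ge-A}c_{\rho,l}(\psi)\,t_j^\rho(\log t_j)^l+O(t_j^{-A}).
\end{equation}
Here $c_{\rho,l}(\psi)$ is independent of $j$ and, for given $K$, depends only on the germ of $\psi$ at $0$.

\subsection{From asymptotics to an identity}
Fix a progression $(t_j)$ in $\CC$, and put $u_{n,j}:=(n-t_j^2)/2t_j$. The \emph{cluster} at $j$ is
\[
f_j:=\sum_{|u_{n,j}|<\delta}a(n)q^n.
\]
Let $\J(B,\delta)$ be the set of isolated $j\ge1$ for which $f_j$ has at most $B$ terms, all with $|u_{n,j}|<\delta/2$.

Let $\mathbf d$ be the finitely additive density obtained as a limit of $|\J\cap[1,X]|/X$ along a fixed nonprincipal ultrafilter. By \eqref{eq:sparse}, the $j$ whose cluster has more than $B$ terms have density $O(1/B)$. The densities of the $j$ having a term with $\delta/2\le|u_{n,j}|<\delta$ are summable over small dyadic $\delta$, for the same reason. Hence
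\begin{equation}\label{eq:good}
\mathbf d\big(\J(B,\delta)\big)\to1\qquad\text{as }B\to\infty\text{ and }\delta=2^{-m}\to0.
\end{equation}
From now on $\delta$ is small and dyadic, and $B$ is large.

\begin{prp}\label{prp:exact}
There are integer-valued polynomials $A_1,\dots,A_k$ and $Q_1,\dots,Q_k$, independent of $B$ and $\delta$, such that each $Q_i(j)-t_j^2$ is constant and
\[
f_j=\sum_{i=1}^kA_i(j)q^{Q_i(j)}\qquad\text{for all large }j\in\J(B,\delta).
\]
The $A_i$ are nonzero and the $Q_i$ are distinct.
\end{prp}
\begin{proof}
Consider the integer moments
\[
M_m(j):=\sum_{|u_{n,j}|<\delta}a(n)n^m=\sum_{|u_{n,j}|<\delta}a(n)(t_j^2+2t_ju_{n,j})^m.
\]
Every power of $u$ agrees on $[-\delta/2,\delta/2]$ with some $\psi^{(K)}$, where $\psi$ is a monomial times a cutoff supported in $(-\delta,\delta)$. The germ of $\psi$ does not depend on $\delta$. So \eqref{eq:on} gives expansions of $M_m(j)$ along $\J(B,\delta)$ to every order. They are compatible by Lemma \ref{lem:dens}(1), and they do not depend on $B$ or $\delta$. By Lemma \ref{lem:dens}(2), there are polynomials $\widehat M_m\in\Q[j]$ with
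\[
M_m(j)=\widehat M_m(j)\qquad\text{for all large }j\in\J(B,\delta).
\]

Choose a subset $\J_0$ of one such set, of positive upper density, on which $f_j$ has exactly $k$ terms. For $j\in\J_0$, the Hankel matrix $(M_{m+m'}(j))_{0\le m,m'<k}$ is invertible by Vandermonde's formula. The monic polynomial whose roots are the exponents of $f_j$ is found by solving a linear system with this matrix. Its coefficients are therefore fixed rational functions of $j$, for large $j\in\J_0$.

Its roots have Puiseux expansions at infinity and are integers on $\J_0$. By Lemma \ref{lem:dens}(2), they are polynomials $Q_i\in\Q[j]$. The corresponding coefficients of $f_j$ solve a Vandermonde system, so they are rational functions of $j$. By the same lemma, they are polynomials $A_i\in\Q[j]$. Hence
\[
\widehat M_m=\sum_iA_iQ_i^m\qquad\text{for every }m\ge0.
\]

Now take any $B$ and $\delta$. For large $j\in\J(B,\delta)$, the cluster $f_j$ and the sum $\sum_iA_i(j)q^{Q_i(j)}$ have the same first $B+k$ moments. Their difference has at most $B+k$ terms, so it is zero.

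By \eqref{eq:good}, these sets of $j$ meet any given residue class infinitely often for suitable $B$ and $\delta$. So the $A_i$ and $Q_i$ are integer-valued. Finally, for arbitrarily small $\delta$, we have $|Q_i(j)-t_j^2|<2\delta t_j$ for infinitely many $j$. Thus $Q_i(j)-t_j^2$ is constant.
\end{proof}

\subsection{Conclusion of the proof}
Let $g$ be the sum, over the progressions in $\CC$, of the series $\sum_i\sum_{j\ge j_0}A_i(j)q^{Q_i(j)}$, with $j_0$ large. By Theorem \ref{thm:Q}, the series $h:=f-g$ satisfies all the hypotheses of this section. We claim that it continues across an arc.

Suppose not. We apply Theorem \ref{thm:osc}(3) and Proposition \ref{prp:combs} to $h$. Differentiation does not kill a nonzero trigonometric series with nonzero frequencies. So there are a progression $(t_j')$ and a pair $(\rho,l)$ for which the functional $c_{\rho,l}$ in \eqref{eq:on}, formed for $h$, is nonzero. Here we fix $A>-\re\rho$ and $K$ large enough for both $f$ and $h$.

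Pass to a subprogression of $(t'_j)$ satisfying one of the following.
\begin{enumerate}
\item It is contained in a progression of $\CC$. By Proposition \ref{prp:exact} and \eqref{eq:good}, for small $\delta$ the clusters of $f$ and $g$ agree at almost all of its points, in the sense that the exceptional proportion can be made arbitrarily small. At these points $S_h(t'_j,\psi^{(K)})=0$.
\item All but a proportion $O(\delta)$ of its points are at distance more than $2\delta$ from $\CC$. At these points $S_g(t'_j,\psi^{(K)})=0$ for large $j$, and \eqref{eq:off} applies to $f$.
\end{enumerate}
In either case, for small $\delta$ and every $\psi$ supported in $(-\delta,\delta)$, we have $S_h(t'_j,\psi^{(K)})=O(j^{-A})$ on a set of positive upper density consisting of $j$ isolated for $h$. Lemma \ref{lem:dens}(1) and \eqref{eq:on} now give $c_{\rho,l}(\psi)=0$ for all such $\psi$. This is a contradiction.

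So $h$ continues across an arc of the unit circle. Its nonzero coefficients have density zero, so Fabry's gap theorem shows that its radius of convergence exceeds $1$. Since its coefficients are integers, $h$ is a polynomial. This proves \eqref{eq:theta}.

By Proposition \ref{prp:exact}, $a(Q_i(j))=A_i(j)\ne0$ for a set of $j$ of positive upper density. If the $a(n)$ are bounded, each $A_i$ is therefore constant. If the count in \eqref{eq:sparse} is $o(\sqrt X)$, there can be no $A_i$ at all. \qed

\section{Andrews' question on bounded coefficients}\label{sec:end}

Applying Theorem \ref{thm:main} to $(1-q^M)f$ covers bounded sequences which are periodic over long stretches.

\begin{corollary}
Let $f=\sum a(n)q^n$ be an Eulerian series with bounded integer coefficients. Suppose that, for some $M\ge1$, we have $a(n+M)\ne a(n)$ for only $O(\sqrt X)$ values $n\le X$. Then
\begin{equation}\label{eq:bounded}
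f=\frac1{1-q^M}\Big(P_0(q)+\sum_{i=1}^kc_i\sum_{j\ge0}q^{Q_i(j)}\Big),
\end{equation}
with $c_i\in\Z$ and with $P_0$ and $Q_i$ as in Theorem \ref{thm:main}. If there are only $o(\sqrt X)$ such values, then $a(n)$ is eventually periodic.
\end{corollary}

Section \ref{sec:main} used the hypergeometric form of $f$ only through property (Q). That property also holds, with $V=\C(q^{1/N})f$, whenever a power of $q$ times $f$ is a modular form of real weight on a subgroup of finite index in $\operatorname{SL}_2(\Z)$. So Theorem \ref{thm:main} applies to such series as well, whether or not the subgroup is congruence.

We have not settled Andrews' question in full. It is natural to ask whether \emph{every} Eulerian series with bounded integer coefficients has the form \eqref{eq:bounded}. Our method needs gaps of length comparable to $\sqrt n$, and so it does not reach series with as many nonzero coefficients as $\sigma$. It also says nothing about Andrews' conjecture that the coefficients of $v_1$ tend to infinity in absolute value without exception, which remains open.

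\begin{thebibliography}{99}
\bibitem{AK} J.E. Andersen and R. Kashaev, \textit{A TQFT from quantum Teichm\"uller theory}, Comm. Math. Phys. 330 (2014), 887--934.
\bibitem{Andrews} G.E. Andrews, \textit{Questions and conjectures in partition theory}, Amer. Math. Monthly 93 (1986), 708--711.
\bibitem{ADH} G.E. Andrews, F.J. Dyson, and D. Hickerson, \textit{Partitions and indefinite quadratic forms}, Invent. Math. 91 (1988), 391--407.
\bibitem{Cohen} H. Cohen, \textit{$q$-identities for Maass waveforms}, Invent. Math. 91 (1988), 409--422.
\bibitem{Dorge} K. D\"orge, \textit{Einfacher Beweis des Hilbertschen Irreduzibilit\"atssatzes}, Math. Ann. 96 (1927), 176--182.
\bibitem{EB} M. El Bachraoui, \textit{Proofs for Andrews' Conjectures 5 and 6 on $v_1(q)$}, arXiv:2604.08013.
\bibitem{FMRS} A. Folsom, J. Males, L. Rolen, and M. Storzer, \textit{Oscillating asymptotics and conjectures of Andrews}, arXiv:2305.16654.
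\bibitem{GK} S. Garoufalidis and R. Kashaev, \textit{From state integrals to $q$-series}, arXiv:1304.2705.
\bibitem{GW} S. Garoufalidis and C. Wheeler, \textit{Modular $q$-holonomic modules}, arXiv:2203.17029.
\bibitem{GZ} S. Garoufalidis and D. Zagier, \textit{Knots and their related $q$-series}, SIGMA 19 (2023), Paper No. 082.
\bibitem{HB} D.R. Heath-Brown, \textit{The distribution and moments of the error term in the Dirichlet divisor problem}, Acta Arith. 60 (1992), 389--415.
\bibitem{Immink} G.K. Immink, \textit{Reduction to canonical forms and the Stokes phenomenon in the theory of linear difference equations}, SIAM J. Math. Anal. 22 (1991), 238--259.
\bibitem{Kalita} J. Kalita, \textit{Exceptional sign pairs in oscillatory asymptotics and conjectures of Andrews}, arXiv:2607.20858.
\bibitem{KKSW} J. Kalita, D. Kundu, M. Storzer, and X. Wang, \textit{On a conjecture of Andrews and almost alternating sign patterns}, arXiv:2607.01210.
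\bibitem{LO} N. Lev and A. Olevskii, \textit{Quasicrystals and Poisson's summation formula}, Invent. Math. 200 (2015), 585--606.
\bibitem{Ono} K. Ono, \textit{Gordon's $\epsilon$-conjecture on the lacunarity of modular forms}, C. R. Math. Acad. Sci. Soc. R. Can. 20 (1998), 103--107.
\bibitem{OR} K. Ono and S. Robins, \textit{Superlacunary cusp forms}, Proc. Amer. Math. Soc. 123 (1995), 1021--1029.
\bibitem{PS} M. van der Put and M.F. Singer, \textit{Galois theory of difference equations}, Lecture Notes in Math. 1666, Springer, 1997.
\bibitem{RW} D. Radchenko and C. Wheeler, \textit{Real quadratic fields and finite quantum dilogarithms I}, arXiv:2609.21892.
\bibitem{SS} J.-P. Serre and H.M. Stark, \textit{Modular forms of weight $1/2$}, Lecture Notes in Math. 627, Springer, 1977, 27--67.
\bibitem{Vigneras} M.-F. Vign\'eras, \textit{Facteurs gamma et \'equations fonctionnelles}, Lecture Notes in Math. 627, Springer, 1977, 79--103.
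\bibitem{WZ} H.S. Wilf and D. Zeilberger, \textit{An algorithmic proof theory for hypergeometric (ordinary and ``$q$'') multisum/integral identities}, Invent. Math. 108 (1992), 575--633.
\end{thebibliography}
\end{document}
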